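\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\tor}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\sM}{\mathsf M}
\newcommand{\sN}{\mathsf N}
\newcommand{\sW}{\mathsf W}
\newcommand{\vt}{\vartheta}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\re}{Re}

\title{Blow Up of Bounded and of Finite Energy Solutions of the Unforced Navier--Stokes Equations in the Geometry of $SL_2(\RR)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Abstract}

We prove finite time blow up for the unforced three-dimensional Navier--Stokes equations on $SL_2(\RR)$ with its standard left invariant metric. The initial velocity is real analytic and bounded together with all its derivatives. The result holds for every viscosity, and for each of the Hodge, Bochner and Ebin--Marsden Laplacians; in the first case the solution is explicit. We deduce that smooth, bounded solutions of finite energy become unbounded in finite time on complete, locally homogeneous three-manifolds of finite volume, such as $\Gamma(3)\backslash SL_2(\RR)$.

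\section{Introduction}

Whether an incompressible fluid, left to itself, can pass from a smooth state to a singular one is a central problem of fluid mechanics. A classical source of exact singular solutions is the class of stagnation-point flows, in which the velocity is linear in some of the coordinates. Inviscid blow up in this class was found by Childress, Ierley, Spiegel and Young \cite{CISY} and by Constantin \cite{Con}. Saxton and T\i\u{g}lay \cite{ST} showed that periodic flows of the form $(u,-u_x{\bf x}'/(n-1))$ are global for $n\ge3$, and Sarria and Saxton \cite{SS} treated the associated one-parameter family of equations. With viscosity, the planar problem is globally regular \cite{CO}, whereas blow up occurs for certain values of the parameter \cite{GJ} and for flows which are linear in all coordinates \cite{Mi}.

These singularities are open to an objection which is discussed in \cite{ST}. The velocity is unbounded from the outset and the energy is infinite, so the breakdown may only reflect the growth of the data. One would like to know whether a stagnation-point mechanism can destroy a solution whose velocity is bounded, or whose energy is finite.

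Other mechanisms have recently produced finite energy singularities in Euclidean space. Blow up from smooth data is known for the Euler equations \cite{O1,ABC}, and for the Navier--Stokes equations driven by a smooth force \cite{O2,LR}. For the unforced Navier--Stokes equations, Alp\"oge and Buckmaster have announced a discretely self-similar singularity (see the account in \cite{LR}). On non-compact manifolds, the literature has concentrated on well-posedness \cite{P} and on the non-uniqueness caused by harmonic vector fields \cite{CC,KM}.

Here we answer the question above by changing the geometry. In a space of exponential volume growth, the field $Y\partial_Y$ which makes a stagnation-point flow unbounded can have length one. We carry this out in Thurston's geometry $\widetilde{SL_2}(\RR)$ and obtain two results, both in dimension three, with no force and no boundary.
\begin{itemize}
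\item On $SL_2(\RR)$ there are bounded, real analytic data for which the speed grows like $(T-t)^{-1}$ at every point (Theorems \ref{th:explicit} and \ref{th:general}).
\item On finite volume manifolds with a suitable cusp, including $\Gamma(N)\backslash SL_2(\RR)$ for $N\ge3$, the Cauchy problem is well-posed for smooth bounded data, and some of its solutions, all of which have finite energy, blow up in $L^\infty$ (Theorems \ref{th:local} and \ref{th:finite}).
\end{itemize}
To our knowledge, neither phenomenon has previously been proved for the unforced Navier--Stokes equations on a curved, complete manifold.

The basic solution is a rigid rotation plus an eigenfield of the curl. This ansatz is familiar from rotating fluids \cite{Dr}, and Heslin and Preston \cite{HP} have developed it on compact manifolds. There the eigenvalue is real and the wave merely oscillates. More generally, the finite-dimensional reductions considered by Tao \cite{T} on compact manifolds conserve energy and cannot blow up. The new point is that in our geometry the curl has bounded eigenfields with \emph{non-real} eigenvalue. The rotation then amplifies the wave, and the wave accelerates the rotation.

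The scope of the results should be kept in mind. The energy which feeds the singularity is drawn from a region of much larger volume. On $SL_2(\RR)$ the total energy is infinite. In finite volume the data are not compactly supported, and the growth that we prove takes place in the cusp; we do not assert that there is a singular point in a compact set. No claim is made about $\RR^3$ or closed manifolds.

The reduced equations are derived in Section \ref{derivation}. Section \ref{local} contains the local theory in finite volume. The singular solutions on $SL_2(\RR)$ are constructed in Section \ref{blowup}, and are transferred to finite volume in Section \ref{finite}.

\section{The Reduced Equations}
\label{derivation}

On an oriented Riemannian three-manifold we consider
\begin{equation}\label{NS}
\partial_tu+\nabla_uu+\nabla p=\nu Lu,\qquad \dv u=0,\qquad Lu=-\curl\curl u+\kappa\Ric u .
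\end{equation}
On divergence free fields, $L=-\nabla^*\nabla+(\kappa-1)\Ric$. The values $\kappa=0,1,2$ give the Hodge Laplacian, the Bochner Laplacian and the deformation Laplacian of Ebin and Marsden \cite{EM}. We allow any real $\kappa$. A smooth solution is called \emph{regular} if $u$, $\nabla p$ and all their covariant derivatives are bounded on compact time intervals.

Let $\mathcal G$ denote $\RR^3$ with coordinates $(\rho,y,x)$ and metric
\[
g=d\rho^2+e^{2\rho}dy^2+(dx+e^\rho dy)^2 .
\]
Regard $y+ie^{-\rho}$ as a point of the hyperbolic plane and $x$ as the angle of a unit tangent vector. Then $\mathcal G$ is the universal cover of the unit tangent bundle $PSL_2(\RR)$, with its standard left invariant metric \cite{Sc}. Taking $x$ modulo $4\pi$ gives $SL_2(\RR)$.

We use the positively oriented orthonormal frame
\[
e_1=\partial_\rho,\qquad e_2=e^{-\rho}\partial_y-\partial_x,\qquad e_3=\partial_x .
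\]
The dual coframe satisfies $d\theta^1=0$ and $d\theta^2=d\theta^3=\theta^1\wedge\theta^2$, so the connection and the curvature have constant components. The volume element is $dV=e^\rho\,d\rho\,dy\,dx$. For $u=\sum u_je_j$ we have
\begin{align*}
\dv u&=e_1u_1+e_2u_2+e_3u_3+u_1,\\
\curl u&=(e_2u_3-e_3u_2,\ e_3u_1-e_1u_3,\ e_1u_2-e_2u_1+u_2+u_3).
\end{align*}

Fix $k\in(0,1)$, and define $\beta>0$, $m$ and $K$ by
\begin{equation}\label{par}
k^2+5\beta^2=1,\qquad m=3\beta,\qquad K=m^2+2k^2=2-\beta^2 .
\end{equation}
Our ansatz is that the components $u_j$ depend only on $t$ and
\[
\vt=kx+m\rho\in\tor=\RR/2\pi\ZZ .
\]
For $k=1/2$ such fields are defined on $SL_2(\RR)$. A prime denotes $\partial_\vt$, and $\av{\cdot}$ is the mean over $\tor$. Put
\[
n=\nabla\vt=(m,-k,k),\qquad U=n\cdot u,\qquad v=u_2+u_3,\qquad w=ku_1-mu_3 .
\]
Then
\begin{equation}\label{ops}
\dv u=U'+u_1,\qquad \curl u=n\times u'+ve_3,\qquad \nabla_uu=Uu'+v(-u_2,u_1,0),
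\end{equation}
where the last formula follows from $\nabla_uu=\frac12\nabla|u|^2-u\times\curl u$.

Incompressibility thus means $u_1=-U'$. In terms of $Y=e^\rho$, particles move according to $\dot\vt=U$, $\dot Y=-YU'$. This is the stagnation-point form of \cite{CISY,ST}, except that the velocity is now bounded.

We look for a pressure $p=p_1(\vt,t)+F(t)\rho$. The gradients of such functions make up exactly the kernel of
\[
\Lambda f=\big(f_2+f_3,\ k(f_1-\av{f_1})-mf_3\big).
\]
If $\dv u=0$, then $\av{u_1}=0$ and $\Lambda u=(v,w)=:\zeta$. The definitions of $U,v,w$ are equivalent to
\begin{equation}\label{inv}
\begin{gathered}
Ku_1=k(mv+2w)+mU,\qquad Ku_2=(K-k^2)v+mw-kU,\\
Ku_3=k^2v-mw+kU,
\end{gathered}
\end{equation}
and incompressibility becomes $KU'+mU=-k(mv+2w)$. Since $m\neq0$, this equation has a unique periodic solution $U=U_\zeta$, which is one derivative smoother than $\zeta$. Hence $\Lambda$ is a bijection from divergence free fields of our form onto arbitrary pairs $\zeta$.

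Applying $\Lambda$ to \eqref{NS}, we find that within the ansatz \eqref{NS} is equivalent to
\begin{equation}\label{red}
\partial_t\zeta+U_\zeta\zeta'=B(\zeta,\zeta)+\nu\D\zeta .
\end{equation}
Here $B$ is the symmetric bilinear map with
\[
B(\zeta,\zeta)=\big(-vu_1,\ kvu_2+k\av{u_1^2-vu_2}\big),
\]
and $\D=K\partial_\vt^2+D$, where $D$ is a matrix Fourier multiplier of order at most one which depends on $\kappa$. The form of $\D$ follows from $Lu=Ku''+C_1u'+C_0u$, with constant matrices $C_0$, $C_1$.

For $\nu>0$ and $r\ge1$, equation \eqref{red} is a semilinear heat equation whose remaining terms define a smooth map $H^r(\tor)\to H^{r-1}(\tor)$. It is therefore locally well-posed in $H^r$. Smooth data yield regular solutions of \eqref{NS}, which persist while the $H^r$ norm is bounded.

\section{Local Existence on Manifolds with Cusps}
\label{local}

A \emph{cusp} is a quotient of $\{\rho\le\rho_0\}\subset\mathcal G$, with $\rho_0\le0$, by a lattice of translations of the $(x,y)$-plane. We call a connected, complete, oriented three-manifold $M$ \emph{cusped} if it is the union of a compact set and finitely many cusps. Such a manifold has finite volume, and its curvature is bounded with all derivatives.

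For example, let $\Gamma(N)$ be the group of matrices in $SL_2(\ZZ)$ congruent to the identity modulo $N$. For $N\ge3$ the manifold $\Gamma(N)\backslash SL_2(\RR)$ is cusped, and each of its lattices is $4\pi\ZZ\times N\ZZ$.

\begin{theorem}\label{th:local}
Let $M$ be cusped and $\nu>0$. Let $u_0$ be a smooth divergence free field, bounded together with all its covariant derivatives. Then \eqref{NS} has a unique maximal regular solution on an interval $[0,T_*)$. If $T_*<\infty$, then $\limsup_{t\uparrow T_*}\|u(t)\|_{L^\infty}=\infty$.
\end{theorem}

In a cusp, let $\bar h(\rho)$ be the mean of a function $h$ over the torus at height $\rho$, and let $\tilde h=h-\bar h$. These tori have bounded diameter. Since $\partial_x=e_3$ and $\partial_y=e^\rho(e_2+e_3)$, there is $\lambda_0>0$, independent of $\rho\le\rho_0$, such that
\begin{equation}\label{poi}
\overline{(e_2h)^2+(e_3h)^2}\ \ge\ \lambda_0\,\overline{\tilde h^2}.
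\end{equation}

Fix $\alpha\in(0,1)$. We write $\|\cdot\|_{j,\alpha}$ for the uniform $C^{j,\alpha}$ norm on $M$, computed in the cusps after lifting to balls of fixed radius in $\mathcal G$. Interior Schauder estimates hold on these balls with uniform constants.

\begin{lemma}\label{lem:p}
Let $j\ge1$ and let $f$ be a vector field in $C^{j,\alpha}$. Up to a constant, there is exactly one function $q$ with bounded gradient such that $\Delta q=\dv f$. It satisfies $\|\nabla q\|_{j,\alpha}\le C_j\|f\|_{j,\alpha}$.
\end{lemma}

\begin{proof}
A harmonic function with bounded gradient is constant, since integration by parts produces boundary terms of size $O(|\rho|e^\rho)$ as $\rho\to-\infty$.

For existence, normalize $\|f\|_{j,\alpha}=1$. Let $\nabla q$ be the orthogonal projection of $f$ onto the $L^2$ closure of $\nabla C_c^\infty(M)$. Then $\Delta q=\dv f$ and $\|\nabla q\|_{L^2}\le C$, which gives the desired bound on compact sets.

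In a cusp, $\Delta=\partial_\rho^2+\partial_\rho+e_2^2+e_3^2$. Averaging shows that $e^\rho(\partial_\rho\bar q-\bar f_1)$ is constant. The constant vanishes because $\nabla q\in L^2$, so $|\partial_\rho\bar q|\le1$. By \eqref{poi}, the function $I=\overline{\tilde q^2}$ satisfies
\[
\partial_\rho^2I+\partial_\rho I\ge\lambda_0I-C,\qquad \int_{-\infty}^{\rho_0}Ie^\rho\,d\rho<\infty .
\]
For each $\eps>0$, the function $I-\eps e^{-\rho}$ is negative along a sequence $\rho\to-\infty$, and is at most $C/\lambda_0$ at any interior maximum. Letting $\eps\to0$ gives $I\le C$.

A unit ball of $\mathcal G$ at height $\rho$ meets $O(e^{-\rho})$ fundamental domains of the lattice, while the volume density there is $O(e^\rho)$. So on each lifted ball, $q$ is within a bounded $L^2$ distance of a constant. The Schauder estimates complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:local}]
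By Lemma \ref{lem:p}, the projection $\mathbb Pf=f-\nabla q$ is bounded on $C^{j,\alpha}$. Let $S(t)$ be the semigroup generated by $-\nu(\nabla^*\nabla+\Ric)$. It preserves divergence free fields. The maximum principle and the parabolic Schauder estimates give, on bounded time intervals,
\[
\|S(t)f\|_{j,\alpha}+t^{1/2}\|S(t)f\|_{j+1,\alpha}\le C_j\|f\|_{j,\alpha}.
\]
For regular solutions, \eqref{NS} is equivalent to
\[
u(t)=S(t)u_0+\int_0^tS(t-t')\,\mathbb P\big(\nu\kappa\Ric u-\dv(u\otimes u)\big)(t')\,dt' .
\]
For a short time the right side is a contraction on a ball of $L^\infty_tC^{2,\alpha}$, which gives existence and uniqueness. Moreover
\[
\|\dv(u\otimes u)\|_{j,\alpha}\le C_j\|u\|_{L^\infty}\|u\|_{j+1,\alpha}.
\]
By Gronwall's inequality with kernel $(t-t')^{-1/2}$, every norm $\|u\|_{j+1,\alpha}$ stays bounded as long as $\|u\|_{L^\infty}$ does. This proves both regularity and the continuation criterion.
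\end{proof}

\section{Blow Up from Bounded Data}
\label{blowup}

\subsection{An Explicit Solution}

With the parameters \eqref{par}, define
\[
Z=e^{i\vt}z,\qquad z=ke_1+(\beta-i)e_2-2\beta e_3,
\]
and
\[
\mu=-1+i\beta,\qquad \sigma=\frac{k\beta}{1+\beta^2},\qquad c=\frac{2+\beta^2}{\beta}.
\]

\begin{theorem}\label{th:explicit}
Let $\kappa=0$ and $\nu\ge0$. Suppose that $b(t)\in\RR$ and $A(t)\in\mathbb C$ satisfy
\begin{equation}\label{ode}
\dot b=k\beta|A|^2-\nu b,\qquad \dot A=\big(\sigma(1-ic)\,b-\nu\mu^2\big)A .
\end{equation}
Then
\begin{equation}\label{sol}
\begin{aligned}
u&=b\,e_3+\re(AZ),\\
p&=2\beta^2|A|^2\rho-2\beta b\re\big((1-\mu^{-1})Ae^{i\vt}\big)-\tfrac12|u|^2
\end{aligned}
\end{equation}
is a regular solution of \eqref{NS} on $\mathcal G$, and on $SL_2(\RR)$ if $k=1/2$. If
\[
|\mu A(0)|\ge b(0)>\nu/\sigma,
\]
then its lifespan $T$ is finite, and at every point both $(T-t)|u|$ and $(T-t)|\curl u|$ lie between two positive constants.
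\end{theorem}

\begin{proof}
We have $n\cdot z=ik$ and $z_2+z_3=i\mu$. The first identity and \eqref{ops} give $\dv Z=0$. The components of $e^{-i\vt}\curl Z=in\times z+i\mu e_3$ are
\[
k\mu,\qquad i(k^2+6\beta^2)=\mu(\beta-i),\qquad i\big(3\beta(\beta-i)+k^2+\mu\big)=-2\beta\mu .
\]
Therefore
\[
\curl Z=\mu Z,\qquad \curl e_3=e_3 .
\]
We also need two cross products:
\begin{equation}\label{cross}
Z\times\bar Z=2i(2\beta e_1+ke_3),\qquad \mu\,e_3\times Z=-ikZ-2\beta\nabla e^{i\vt}.
\end{equation}
The first is immediate. In the second, both sides equal $e^{i\vt}(-i(1+\beta^2),\,k\mu,\,0)$.

For $u$ as in \eqref{sol}, it follows that
\begin{align*}
u\times\curl u&=b\re\big((\mu-1)A\,e_3\times Z\big)+\tfrac14|A|^2(\bar\mu-\mu)\,Z\times\bar Z\\
&=\re\big(-ik(1-\mu^{-1})\,bAZ\big)+k\beta|A|^2e_3+\nabla\big(p+\tfrac12|u|^2\big),
\end{align*}
where we used $e_1=\nabla\rho$. Now $-ik(1-\mu^{-1})=\sigma(1-ic)$ and $Lu=-be_3-\re(\mu^2AZ)$. So \eqref{NS} follows from \eqref{ode}.

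Put $a=|\mu A|$. Then
\[
\dot b=\sigma a^2-\nu b,\qquad \dot a=\big(\sigma b-\nu(1-\beta^2)\big)a,
\]
and hence
\begin{equation}\label{cas}
\frac d{dt}(a^2-b^2)=-2\nu(1-\beta^2)(a^2-b^2)+2\nu\beta^2b^2 .
\end{equation}
Thus the inequality $a^2\ge b^2$ persists. It gives $\dot b\ge\sigma b^2-\nu b$, so $b$ increases and $\dot b\ge\eps b^2$ with $\eps=\sigma-\nu/b(0)>0$. Since $a$ remains finite while $b$ does, $b\to\infty$ at a finite time $T$.

We also obtain $\int_0^tb^2\le b/\eps$, so \eqref{cas} gives $a^2=b^2+O(b)$. Consequently $\dot b=\sigma b^2+O(b)$, and $\sigma(T-t)b\to1$. This proves the upper bounds. For the lower bounds, note that the vector $2\beta e_1+ke_3$ is orthogonal to $\re z$ and $\operatorname{Im}z$. Its scalar product with either $u$ or $\curl u$ therefore equals $kb$.
\end{proof}

The relations \eqref{par} were chosen so that $Z\times\bar Z$ has no $e_2$ component, which is what closes the system. Observe that the pressure is periodic in $x$ and independent of $y$. We show at the end of Section \ref{finite} that \eqref{sol} is the only regular solution with these symmetries and the given data. In particular, its blow up is not due to an arbitrary choice of a harmonic pressure of the kind used in \cite{CC,KM}.

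\subsection{The General Viscous Term}

The metric $g$ is not Einstein, so \eqref{sol} is no longer exact when $\kappa\ne0$. For $\nu=0$, the system \eqref{ode} has the solution $b=e^s/\sigma$, $A=e^{(1-ic)s}/(i\mu\sigma)$, where $s=-\log(T-t)$. The corresponding Euler flow is $e^su^*(\vt-cs)$, with
\[
u^*(\phi)=\frac1\sigma\Big(e_3+\re\frac{e^{i\phi}z}{i\mu}\Big).
\]
As in the last proof, $u^*$ vanishes nowhere. We show that this profile survives any of the viscous terms.

\begin{theorem}\label{th:general}
Let $\nu>0$ and $\kappa\in\RR$. There are $T,\delta,C>0$ and a regular solution of \eqref{NS} on $\mathcal G\times[0,T)$, of the form described in Section \ref{derivation}, such that the components of $u(0)$ are trigonometric polynomials in $\vt$ and
\[
\big|(T-t)\,u-u^*\big(\vt+c\log(T-t)\big)\big|\le C(T-t)^\delta,\qquad (T-t)|u|\ge C^{-1}.
\]
For $k=1/2$ the solution is defined on $SL_2(\RR)$.
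\end{theorem}

We follow a known strategy, used for instance in \cite{MRRS}. The linearized operator is shown to be dissipative up to a compact term, and the remaining directions are handled by a topological argument.

Let $\zeta^*=\Lambda u^*$ and $\phi=\vt-cs$, and write $\zeta=e^s(\zeta^*+\xi)(\phi,s)$. Then \eqref{red} becomes
\begin{equation}\label{pert}
\partial_s\xi=\A\xi+B(\xi,\xi)-U_\xi\xi'+\nu e^{-s}\D(\zeta^*+\xi),
\end{equation}
where
\[
\A\xi=-V\xi'-\xi-U_\xi\zeta^{*\prime}+2B(\zeta^*,\xi),\qquad V=U^*-c .
\]
From $z_2+z_3=i\mu$ and $n\cdot z=ik$ we find
\begin{equation}\label{prof}
kv^*=\frac{1+\beta^2}{\beta}(1+\cos\phi),\qquad V=\sin\phi-\frac{1+\cos\phi}\beta .
\end{equation}

\begin{lemma}\label{lem:diss}
There are $r\in(1,3/2)$, $\delta_0>0$, a smooth positive definite matrix $\sW(\phi)$ and finitely many smooth functions $\psi_j$ with the following property. Equip $H=H^r(\tor;\RR^2)$ with the inner product
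\[
(\xi,\eta)=\int_\tor\sW J\xi\cdot J\eta\,d\phi,\qquad J=(1-\partial_\phi^2)^{r/2},
\]
and with the associated norm $\|\cdot\|$. Then for all smooth $\xi$,
\begin{equation}\label{diss}
(\A\xi,\xi)\le-2\delta_0\|\xi\|^2+\sum_j(\xi,\psi_j)^2 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{inv}, we have $\A=-V\partial_\phi-1+\sM$ up to an operator which gains one derivative, where
\[
\sM=\begin{pmatrix}-u_1^*-kmv^*/K&-2kv^*/K\\ ku_2^*+k(K-k^2)v^*/K&kmv^*/K\end{pmatrix}.
\]
Using $u_1^*=-V'$ and $U^*=mu_1^*+kv^*-2ku_2^*$, we get
\[
\operatorname{tr}\sM=V',\qquad \det\sM=kv^*(2kv^*-U^*)/K .
\]

By \eqref{prof}, $V$ has exactly two zeros. At $\phi_-=\pi$ we have $V'=-1$ and $v^*=0$, so $\sM$ has eigenvalues $0$ and $-1$. At $\phi_+=2\arctan(1/\beta)$ we have $V'=1$, $kv^*=2\beta$ and $U^*=c$, so the characteristic polynomial of $\sM$ is
\[
\lambda^2-\lambda-\frac{4-6\beta^2}{2-\beta^2}.
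\]
Its roots are real, and its value at $\lambda=2$ is $4\beta^2/(2-\beta^2)>0$. Hence the larger root $\lambda_+$ is less than $2$. Choose $r$ with $\max(1,\lambda_+-\frac12)<r<\frac32$, and put
\[
\sN=\sM-\big(1+(r-\tfrac12)V'\big)\,\mathrm{Id}.
\]
The largest eigenvalue of $\sN$ is $r-\frac32<0$ at $\phi_-$, and $\lambda_+-\frac12-r<0$ at $\phi_+$.

Let $\Phi_\tau$ be the flow of $V$. Define $\Psi(\tau,\phi)$ by $\partial_\tau\Psi=\sN(\Phi_\tau\phi)\Psi$ and $\Psi(0,\phi)=\mathrm{Id}$. On a small interval about either zero, $\sN$ is strictly dissipative for a suitable fixed norm. Each orbit visits each of these intervals at most once, and spends a uniformly bounded time outside them. So $\Psi\to0$ as $\tau\to\infty$, uniformly in $\phi$. For large $\tau_0$, the smooth matrix $\sW=\int_0^{\tau_0}\Psi^T\Psi\,d\tau$ therefore satisfies
\[
V\sW'+\sW\sN+\sN^T\sW=\Psi(\tau_0)^T\Psi(\tau_0)-\mathrm{Id}\le-\tfrac12\mathrm{Id}.
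\]

By the symbol calculus, $J\A J^{-1}=-V\partial_\phi-rV'-1+\sM$ up to an operator of order $-1$. An integration by parts gives
\[
2(\A\xi,\xi)=\int_\tor(V\sW'+\sW\sN+\sN^T\sW)J\xi\cdot J\xi\,d\phi+(\mathcal C\xi,\xi),
\]
with $\mathcal C$ compact on $H$. For any $\eps>0$, a compact form is bounded above by $\eps\|\xi\|^2$ plus a finite sum $\sum(\xi,\psi_j)^2$ with smooth $\psi_j$. This proves \eqref{diss}.
\end{proof}

\begin{lemma}\label{lem:Q}
There are $\delta\in(0,1/2)$ and finitely many smooth functions $h_i$ such that, for a suitable choice of signs, the quadratic form $Q(\xi)=\|\xi\|^2+\sum_i\pm(\xi,h_i)^2$ satisfies
\[
Q\big((\A+\delta)\xi,\xi\big)\le-\tfrac12\delta_0\|\xi\|^2
\]
for all smooth $\xi$. Here $Q(\cdot,\cdot)$ is the associated symmetric bilinear form.
\end{lemma}

\begin{proof}
The operators $\A$ and $\A^*$ are bounded perturbations of $\mp V\partial_\phi$. They generate strongly continuous groups on $H$, and $C^\infty$ is a core for both.

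By \eqref{diss}, $\A$ is a finite rank perturbation of a generator whose semigroup has norm at most $e^{-2\delta_0\tau}$. Compact perturbations preserve the essential growth bound. To the right of that bound, the spectrum consists of isolated eigenvalues of finite multiplicity and determines the growth of the semigroup \cite[Sections IV.2 and V.3]{EN}. We may therefore choose $0<\delta<\min(\delta_0,1/2)$ so that $\A_\delta=\A+\delta$ has an exponential dichotomy. That is, there are complementary projections $P_s$, $P_u$, commuting with the group, such that $e^{\tau\A_\delta}P_s$ and $e^{-\tau\A_\delta}P_u$ decay exponentially in norm as $\tau\to\infty$.

Define
\[
Q_0(\xi)=\|\xi\|^2+4\sum_j\int_0^\infty\Big[(e^{\tau\A_\delta}P_s\xi,\psi_j)^2-(e^{-\tau\A_\delta}P_u\xi,\psi_j)^2\Big]d\tau .
\]
Differentiating along the group and using \eqref{diss}, we obtain
\[
Q_0(\A_\delta\xi,\xi)=(\A_\delta\xi,\xi)-2\sum_j\big[(P_s\xi,\psi_j)^2+(P_u\xi,\psi_j)^2\big]\le-\delta_0\|\xi\|^2 .
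\]
The integrands have the form $(\xi,h(\tau))^2$. Since the $\psi_j$ are smooth, each $h(\tau)$ is continuous and decays exponentially in the graph norm of $\A^*$. Replace the integrals by finite Riemann sums, and then replace each vector by a smooth one which is close in that graph norm. Because
\[
(\A_\delta\xi,h)(\xi,h)=(\xi,\A_\delta^*h)(\xi,h),
\]
this changes $Q_0(\A_\delta\xi,\xi)$ by an arbitrarily small multiple of $\|\xi\|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:general}]
We first bound the remaining terms of \eqref{pert}. For $r\ge1$,
\[
\|[J,U]\xi'\|_{L^2}\le C\|U\|_{H^{r+1}}\|\xi\|_{H^r}.
\]
This follows from Young's inequality for Fourier coefficients and the bound
\[
\big|(1+j^2)^{r/2}-(1+l^2)^{r/2}\big|\le C|j-l|\big(1+|j-l|^{r-1}+|l|^{r-1}\big).
\]
Also $\|U_\xi\|_{H^{r+1}}\le C\|\xi\|$, and $H^r$ is an algebra. Integrating by parts, we obtain
\[
\big|\big(B(\xi,\xi)-U_\xi\xi',\xi\big)\big|\le C\|\xi\|^3,\qquad (\D\xi,\xi)\le C\|\xi\|^2 .
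\]
In the second estimate the first order terms are absorbed by the dissipation. Since the $h_i$ are smooth, both estimates also hold with $Q(\cdot,\cdot)$ in place of $(\cdot,\cdot)$.

Let $\eta=e^{\delta s}\xi$. For smooth solutions of \eqref{pert} with $s\ge0$ we conclude that
\begin{equation}\label{two}
\frac d{ds}Q(\eta)\le-\delta_0\|\eta\|^2+\mathcal R,\qquad \frac d{ds}\|\eta\|^2\le C_1\|\eta\|^2+\mathcal R,
\end{equation}
where $\mathcal R=Ce^{-\delta s}(1+\|\eta\|^3)$.

The form $Q$ is positive on a subspace of finite codimension. Choose a subspace $E$ of maximal dimension on which $Q$ is negative definite. By density we may assume that $E$ consists of trigonometric polynomials. Let $\Pi$ be the $Q$-orthogonal projection onto $E$. By maximality $Q\ge0$ on $\ker\Pi$, so $Q(\Pi\eta)\le Q(\eta)$.

At a large time $s_0$, take initial data $\eta(s_0)$ in the compact ellipsoid
\[
\mathcal E=\{\eta\in E:\ Q(\eta)\ge-1\}.
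\]
Choose $C_*$ with $C_*^2>\max_{\mathcal E}\|\eta\|^2+2C_1/\delta_0+1$. Suppose that $Q(\eta)\ge-1$ and $\|\eta\|\le C_*$ on $[s_0,s_1]$. If $s_0$ is large, then $\int_{s_0}^{s_1}\mathcal R\,ds\le1$. As $Q(\eta(s_0))\le0$, the first inequality in \eqref{two} gives $\delta_0\int_{s_0}^{s_1}\|\eta\|^2ds\le2$. The second then gives $\|\eta(s_1)\|<C_*$. Hence the solution exists, and satisfies $\|\eta\|<C_*$, for as long as $Q(\eta)\ge-1$.

When $Q(\eta)=-1$, the norm $\|\eta\|$ is bounded below by a fixed positive constant. Enlarging $s_0$, we see from \eqref{two} that $dQ/ds<0$ at such a time. Suppose that every solution starting in $\mathcal E$ reaches the level $Q=-1$. By this transversality and by continuous dependence, the first point $\eta_1$ at which it does so is a continuous function of $\eta(s_0)$, equal to $\eta(s_0)$ on $\partial\mathcal E$. The map
\[
\eta(s_0)\mapsto\Pi\eta_1/\sqrt{-Q(\Pi\eta_1)}
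\]
then retracts $\mathcal E$ onto $\partial\mathcal E$, contrary to Brouwer's theorem. (If $E=\{0\}$, then $Q\ge0$ and the level is never reached.)

Some solution therefore satisfies $\|\xi(s)\|\le C_*e^{-\delta s}$ for all $s\ge s_0$. Set $T=e^{-s_0}$. The first estimate of the theorem follows from \eqref{inv} and $H^r\subset C^0$. The second follows from the first when $s_0$ is large, since $u^*$ vanishes nowhere.
\end{proof}

\section{Finite Energy Solutions}
\label{finite}

We now show that the evolution far down a cusp is governed by the solutions of the last section, whatever happens in the rest of the manifold.

\begin{theorem}\label{th:finite}
Let $\nu>0$ and $\kappa\in\RR$. Let $M$ be a cusped manifold with a cusp on which $e^{ikx}$ is well defined for some $k\in(0,1)$; for example, $M=\Gamma(N)\backslash SL_2(\RR)$ with $N\ge3$ and $k=1/2$. Let $u^\sharp$ be a singular solution from Theorem \ref{th:general}, or from Theorem \ref{th:explicit} if $\kappa=0$, with blow up time $T$.

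There exist data $u_0$ as in Theorem \ref{th:local} such that $|u_0-u^\sharp(0)|\to0$ at infinity in this cusp. For every such $u_0$, the maximal regular solution satisfies
\[
T_*\le T,\qquad \limsup_{t\uparrow T_*}\|u(t)\|_{L^\infty(M)}=\infty .
\]
For $t<T_*$ it belongs to $H^j(M)$ for all $j$. If $\kappa\in\{0,1,2\}$, its energy is nonincreasing.
\end{theorem}

\begin{proof}
Let $X$ be a bounded divergence free field in the cusp. Averaging $\dv X=0$ shows that $e^\rho\bar X_1$ is constant, and letting $\rho\to-\infty$ gives
\begin{equation}\label{flux}
\bar X_1=0 .
\end{equation}
In particular, $u^\sharp(0)$ has no flux through the tori. By de Rham's theorem it equals $\curl\Theta$ in the cusp, for some smooth field $\Theta$. Multiplying $\Theta$ by a cutoff which equals $1$ for $\rho\le\rho_0-1$ and vanishes near $\rho_0$, and taking the curl, we get an admissible $u_0$.

The statement about $H^j$ holds because the volume is finite. Boundary terms vanish at infinity in the cusps, so the energy identity holds. The dissipation is $\nu\|\curl u\|_{L^2}^2$, $\nu\|\nabla u\|_{L^2}^2$ or $2\nu\|\operatorname{Def}u\|_{L^2}^2$ for $\kappa=0,1,2$ respectively.

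Fix $t_1<\min(T,T_*)$. In the cusp, for $0\le t\le t_1$, put $X=u-u^\sharp$ and $q=p-p^\sharp$. Then
\begin{equation}\label{diff}
\partial_tX+\nabla_uX+\nabla_Xu^\sharp+\nabla q=\nu LX .
\end{equation}
The commutator of two divergence free fields is divergence free, so $\dv\nabla_uX=\dv\nabla_Xu$. Hence
\begin{equation}\label{pdiff}
-\Delta q=\dv f,\qquad f=\nabla_X(u+u^\sharp)-\nu\kappa\Ric X,\qquad |f|\le C|X| .
\end{equation}
The functions $\tilde q$ and $\nabla\tilde q$ are bounded, since $\nabla q$ is bounded and the tori have bounded diameter.

Fix $0<\eps\le\min(1,\lambda_0/2)$. For $R<\rho_0-1$ let
\[
\psi(\rho)=\frac1{\cosh\eps(\rho-R)},\qquad \chi=e^{-\rho}\psi .
\]
Then $\chi\,dV=\psi\,d\rho\,dy\,dx$. We have $|\nabla\chi|\le2\chi$ and, crucially,
\[
|\Delta\chi|=e^{-\rho}\,|\partial_\rho^2\psi-\partial_\rho\psi|\le2\eps\chi .
\]
In the integrations by parts below there are no boundary terms at $-\infty$, and those at $\rho_0$ are $O(\psi(\rho_0))$. All constants are independent of $R$. Put
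\[
E_R(t)=\int\chi|X|^2\,dV .
\]

Multiply \eqref{pdiff} by $\chi\tilde q$ and integrate. The mean $\bar q$ drops out, leaving
\[
\int\chi|\nabla\tilde q|^2\,dV-\frac12\int(\Delta\chi)\,\tilde q^2\,dV\le\int\chi|f|\big(|\nabla\tilde q|+2|\tilde q|\big)\,dV+C\psi(\rho_0).
\]
By \eqref{poi} and the choice of $\eps$, this yields
\begin{equation}\label{pest}
\int\chi|\nabla\tilde q|^2\,dV\le CE_R+C\psi(\rho_0).
\end{equation}

Next take the scalar product of \eqref{diff} with $\chi X$. By \eqref{flux}, the mean pressure does no work:
\[
\int\chi X\cdot\nabla q\,dV=\int\chi X\cdot\nabla\tilde q\,dV .
\]
This term is controlled by \eqref{pest}. For the viscous term we use $X\cdot LX\le\frac12\Delta|X|^2+C|X|^2$, and for the transport term we use $X\cdot\nabla_uX=\frac12\dv(|X|^2u)$. After integration by parts,
\[
\frac{d}{dt}E_R\le CE_R+C\psi(\rho_0).
\]
As $R\to-\infty$, both $E_R(0)$ and $\psi(\rho_0)$ tend to zero, and therefore so does $E_R(t_1)$. Since $\int\chi\,dV$ stays bounded below, we conclude that
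\[
\|u(t_1)\|_{L^\infty(M)}\ge\inf|u^\sharp(t_1)|\ge\frac{1}{C(T-t_1)},
\]
where the last constant depends only on $u^\sharp$. This rules out $T_*>T$. The blow up of the $L^\infty$ norm at $T_*$ now follows from Theorem \ref{th:local}.
\end{proof}

The hypothesis on $u_0$ concerns only its limit in one cusp. Blow up therefore persists under arbitrarily large compactly supported, divergence free changes of the data, and under any compactly supported change of the metric that keeps them divergence free.

The same computation gives the uniqueness statement made after Theorem \ref{th:explicit}. Consider regular solutions on $\mathcal G$ whose velocity and pressure are independent of $y$ and have period $2\pi/k$ in $x$. For such functions \eqref{poi} holds at every height, with $\lambda_0=k^2$. We may then integrate over all $\rho\in\RR$, with no boundary terms, and obtain $dE_R/dt\le CE_R$. Two such solutions with the same data consequently coincide.

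\end{document}
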